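\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{df}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\cM}{\mathcal M}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fus}{\circledast}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\irr}{\mathrm{irr}}
\newcommand{\bV}{\mathbf V}

\begin{document}
\title[Confluence of wild character varieties]{Confluence of wild character varieties, open embeddings and the irregular Deligne--Simpson problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every wild character variety for $GL_n(\C)$, of any genus and with arbitrary, possibly ramified, irregular singularities, is an open subset of a tame character variety of the same rank and genus. The embedding is symplectic and has dense image in the locus of irreducible representations. It is composed of two moves, which extend to all ranks the hole-hooking and the cusp removal of Chekhov, Mazzocco and Rubtsov. Together with known results on the tame case, this solves the irregular Deligne--Simpson problem for $GL_n(\C)$ for all formal types, and shows that these wild character varieties are irreducible and normal. The local form of the theorem fails for $PGL_7(\C)$.
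\end{abstract}

\maketitle

\section{Introduction}

Each Painlev\'e equation has a monodromy manifold, an affine surface which parametrises the monodromy and Stokes data of a linear system of rank two. Chekhov, Mazzocco and Rubtsov \cite{CMR} described these surfaces by means of spheres with holes and bordered cusps, a pole of Katz invariant $\kappa$ giving a hole with $2\kappa$ cusps. They attached to each sphere a Poisson manifold, the decorated character variety, and recovered the monodromy manifold from a Poisson subalgebra. They also realised the confluence of the Painlev\'e equations by two {\it chewing-gum moves}, hole-hooking and cusp removal, which give inclusions between the Poisson algebras of the decorated varieties.

The analogues of the monodromy manifolds in arbitrary rank and genus are the wild character varieties of Boalch \cite{B1} and, when the singularities are ramified, of Boalch and Yamakawa \cite{BY}. It is natural to ask what confluence does to them. Klime\v s \cite{Kl} found a birational map between the monodromy manifolds of $PV$ and $PVI$. Paul and Ramis \cite{PR} proved that it is symplectic and asked for such maps in the other cases. The most general answer known to us is due to Hiroe and Yamakawa \cite{HY}. For any reductive group and {\it unramified} singularities, they construct a Poisson map from the wild character variety to a tame one. They prove that it is birational, provided that both varieties are irreducible and both have stable points.

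In this paper we treat all singularities, ramified or not, for $G=GL_n(\C)$. We obtain open embeddings rather than birational maps, and we assume neither irreducibility nor the existence of stable points.

Let $\Theta$ be an irregular class and $C$ a choice of conjugacy classes for the formal monodromy. We write $\cA(\Theta;C)$ for the quasi-Hamiltonian $G$-space of Stokes data on a disc, and $\fus$ for the fusion product. The definitions are recalled in Section \ref{se:wild}.

\begin{theorem}\label{th:local}
Let $\Theta$ be any irregular class of rank $n$, with Katz invariant $\kappa$, and let $C$ be arbitrary. There are conjugacy classes $\fc_0,\dots,\fc_{\lceil\kappa\rceil}$ of $G$ and an equivariant open embedding
$$
\cA(\Theta;C)\hookrightarrow\fc_0\fus\dots\fus\fc_{\lceil\kappa\rceil}
$$
which preserves the moment map and the two-form.
\end{theorem}

The classes $\fc_i$ are produced by an explicit algorithm, which involves finitely many auxiliary parameters in $\C^*$. These are always taken generic, in the sense of Section \ref{se:algorithm}.

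Now fix a compact Riemann surface with marked points and formal data $(\Theta,C)$ at each of them. Let $\cM(\Theta,\overline C)$ be the wild character variety with formal monodromies in the closures of the classes. Let $\cM^\irr(\Theta,C)$ be the symplectic manifold of its irreducible points with formal monodromies in the classes themselves. Replacing each marked point by $\lceil\kappa\rceil+1$ punctures with the classes of Theorem \ref{th:local} gives tame varieties $\cM(\overline\fc)$ and $\cM^\irr(\fc)$.

\begin{theorem}\label{th:global}
For every genus, every rank and all formal data:
\begin{itemize}
\item[(a)] there is a Poisson open embedding $\cM(\Theta,\overline C)\hookrightarrow\cM(\overline\fc)$;
\item[(b)] it restricts to a symplectic open embedding $\cM^\irr(\Theta,C)\hookrightarrow\cM^\irr(\fc)$;
\item[(c)] the image of the latter is dense. In particular, $\cM^\irr(\Theta,C)$ is nonempty if and only if $\cM^\irr(\fc)$ is.
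\end{itemize}
\end{theorem}

The irregular Deligne--Simpson problem asks which formal types occur in an irreducible connection on $\mathbb P^1$. Its additive, unramified version was solved by Hiroe \cite{Hi}. The ramified results that we know concern one isoclinic irregular point and at most one tame point \cite{KLMNS,JY}; see also \cite{KW}. Part (c) reduces the general problem for $GL_n$ to the tame one, which was settled by Crawley-Boevey with Shaw and Hubery \cite{CBS,CBH}, and by Shu \cite{Sh1}. This gives a complete answer in terms of a root system (Corollary \ref{co:DS}). In the same way, part (a) and a theorem of Shu \cite{Sh2} show that $\cM(\Theta,\overline C)$ is irreducible and normal (Corollary \ref{co:irred}). These tame results are used only in the two corollaries.

Our method is to turn the chewing-gum moves into open embeddings:
\begin{itemize}
\item {\it Hole-hooking} compares an edge of integer slope $k$ of the Newton polygon with an edge of slope $k-1$ and one more puncture.
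\item {\it Cusp removal} compares an edge of non-integer slope with two edges whose slopes are its Farey parents.
\end{itemize}
The first move is essentially the unfolding of \cite{HY}, made one puncture at a time. The second is what removes the ramification. It rests on the opening of a crossing in a positive braid, a familiar operation on braid varieties \cite{Me,CGGS}. The description of Stokes data by flags along a front goes back to Deligne and Malgrange; see \cite{B2,STWZ}.

The paper is organised as follows. Section \ref{se:wild} recalls the wild character varieties, and Section \ref{se:fronts} describes them by fronts. The two moves are constructed in Section \ref{se:moves}. In Section \ref{se:algorithm} we prove Theorem \ref{th:local} and parts (a), (b) of Theorem \ref{th:global}, and in Section \ref{se:density} we prove part (c). Section \ref{se:appl} contains the applications. The Appendix shows that Theorem \ref{th:local} does not extend to all reductive groups, even birationally.

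\section{Wild character varieties and their symplectic structure}\label{se:wild}

\subsection{Words and two-forms}
All varieties are complex and reduced. As in \cite{Me}, for $GL_n$-valued maps $y_i$, called {\it letters}, we put
$$
(y|y')=\tfrac12\operatorname{Tr}\bigl(y^{-1}dy\wedge dy'\,y'^{-1}\bigr),\qquad
(y_1|\dots|y_N)=\sum_{i=2}^N(y_1\cdots y_{i-1}|y_i).
$$
Direct computation gives
\begin{equation}\label{eq:cocycle}
(\cdots|y|y'|\cdots)=(\cdots|yy'|\cdots)+(y|y'),\qquad (y|y')+(y'^{-1}|y^{-1})=0 .
\end{equation}
The term $(y|y')$ vanishes in each of the following cases: one letter is constant; $y'=y^{-1}$; the letters are supported in different diagonal blocks; one lies in a parabolic subgroup and the other in its unipotent radical. Such letters can be multiplied or separated {\it freely}, that is, without changing the form. For instance, a letter $l$ in a Levi subgroup passes freely through a letter $u$ in the unipotent radical, by $lu=(lul^{-1})l$. It also follows from (\ref{eq:cocycle}) that words can be rotated:
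\begin{equation}\label{eq:rot}
(g|y_1|\dots|y_N|g^{-1})=(gy_1|y_2|\dots|y_N|y_1|(gy_1)^{-1}).
\end{equation}

\begin{df}
A {\it space of rank $n$} is a smooth $GL_n$-variety $X$ with an equivariant map $\mu:X\to GL_n$ and a two-form $\omega$ whose pull-back under the action $(g,x)\mapsto gx$ is $\omega+(g|\mu|g^{-1})$. An {\it embedding} $X\hookrightarrow X'$ is an equivariant open embedding preserving $\mu$ and $\omega$.
\end{df}

The basic examples are the quasi-Hamiltonian spaces of \cite{AMM}. A conjugacy class $\{gcg^{-1}\}$ has the form $(g|c|g^{-1})$. The double $D=G\times G$ has $\mu=xyx^{-1}y^{-1}$ and $\omega=(x|y|x^{-1}|y^{-1})$. The fusion $X\fus X'$ is $X\times X'$ with the map $\mu\mu'$ and the form $\omega+\omega'+(\mu|\mu')$. For $\tau\in\C^*$, the space $\tau X$ is $X$ with $\mu$ replaced by $\tau\mu$.

Our spaces are built from conjugacy classes, and $\overline X$ denotes the variety obtained on replacing every class by its closure. All the isomorphisms and embeddings below extend to these varieties by the same formulae.

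\subsection{Stokes data}
An {\it irregular class} $\Theta$ of rank $n$ is a finite set of distinct polynomials $q_a$, $a\in J$, in a root of $z^{-1}$, without constant term, with multiplicities $m_a$ of sum $n$. Continuation around $z=0$ is required to act on $J$ by a permutation $\pi$ preserving the multiplicities. The {\it Katz invariant} $\kappa(\Theta)\in\mathbb Q_{\ge0}$ is the largest pole order of the $q_a$.

We call the elements of $J$ {\it sheets}, and write $m_I$ for the multiplicity on a cycle $I$ of $\pi$. Put $E_a=\C^{m_I}$ for $a\in I$, and call this the {\it fibre} of $I$. The group $H=\prod_IGL_{m_I}$ acts diagonally on $E=\bigoplus_aE_a=\C^n$. Suppose that each cycle carries a space $(X_I,\mu_I,\omega_I)$ of rank $m_I$. Put $h=w_\pi l$, where $w_\pi:E_a\to E_{\pi a}$ is the permutation matrix and $l$ is block diagonal, with $\mu_I$ in one block of each cycle and the identity in the others. Let $\mathrm{Sto}_1,\dots,\mathrm{Sto}_d$ be the Stokes groups of the successive singular directions. Define
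\begin{gather*}
\cA(\Theta;X)=\Bigl(G\times\prod_i\mathrm{Sto}_i\times\prod_IX_I\Bigr)\Big/H,\\
\mu=gS_1\cdots S_dhg^{-1},\qquad\omega=\sum_I\omega_I+(g|S_1|\dots|S_d|h|g^{-1}).
\end{gather*}
When the $X_I$ are conjugacy classes $C_I$, this is the fission space of \cite{B1,BY} reduced at the given formal monodromy. Indeed, after a rotation, the bracket expands to their two-form, up to an overall sign which is a matter of convention.

For a compact Riemann surface with marked points, let
\begin{equation}\label{eq:Z}
Z=D\fus\dots\fus D\fus\cA(\Theta_1;C_1)\fus\cA(\Theta_2;C_2)\fus\cdots,
\end{equation}
with one double for each handle and one factor $\cA$ for each marked point. The variety $\overline Z$ is affine, and $\cM(\Theta,\overline C)$ is the affine quotient of $\mu^{-1}(1)\subset\overline Z$ by $G$. The tame case is the one in which all $\Theta_i$ are trivial, so that the factors $\cA$ are conjugacy classes.

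A point of $\overline Z$ is a collection of linear maps between $\C^n$ and the fibres of the cycles, up to changes of basis in the fibres. Stokes subsystems are collections of subspaces preserved by these maps. As for any quiver representation \cite{Ki}, a point $z$ is therefore irreducible if and only if no non-central one-parameter subgroup $\chi$ of $G$ has a limit $\lim_{s\to0}\chi(s)z$ in $\overline Z$. The irreducible part of $\mu^{-1}(1)\subset Z$ is smooth, and the kernel of $\omega$ on it consists of the tangent vectors to the $G$-orbits \cite{AMM,B1,BY}. Its quotient is $\cM^\irr(\Theta,C)$.

\section{Combinatorial description of the Stokes data}\label{se:fronts}

\subsection{Fronts}
\begin{df}
A {\it front} $f$ consists of $J$, $\pi$, $m_a$ as above and continuous functions $f_a:\mathbb R\to\mathbb R$ with $f_{\pi a}(t+1)=f_a(t)$. For $a\ne b$, the zeros of $f_a-f_b$, called {\it crossings}, must be isolated sign changes. An {\it isotopy} is a continuous family of fronts in which the crossings of each pair move continuously, without colliding, appearing or disappearing.
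\end{df}

At a time which is not a crossing, the sheets are ordered by height. This order filters $E$ by the subspaces $\bigoplus_{b\le a}E_b$. Choose increasing such times $t_j$, $j\in\Z$, with $t_{j+p}=t_j+1$, so that each pair of sheets crosses at most once between consecutive times. Let $U_j$ be the unipotent radical of the stabiliser of the filtration at $t_j$. If the cycles carry spaces $X_I$, we define $\cF(f;X)$ as the quotient of $G\times U_1\times\dots\times U_p\times\prod X_I$ by the {\it gauge transformations}
\begin{align*}
(g,u_j,x)&\mapsto(g\ell^{-1},\ \ell u_j\ell^{-1},\ \ell x),&&\ell\in H,\\
(g,u_j,x)&\mapsto(g\gamma_1,\ \gamma_j^{-1}u_j\gamma_{j+1},\ x),&&\gamma_j\in U_{j-1}\cap U_j,\quad\gamma_{p+1}=h\gamma_1h^{-1}.
\end{align*}
They act freely. The quotient is a bundle over $G/H(U_0\cap U_1)$ whose fibre is the product of $\prod X_I$ and an affine space. We put
\begin{equation}\label{eq:word}
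\mu=gu_1\cdots u_phg^{-1},\qquad\omega=\sum_I\omega_I+(g|u_1|\dots|u_p|h|g^{-1}).
\end{equation}

The form descends to the quotient, because it is unchanged by gauge transformations with variable $\gamma_j$ and $\ell$. For the $\gamma_j$ this follows from free multiplication and (\ref{eq:rot}). Under $\ell$, by (\ref{eq:cocycle}), the bracket decreases by
$$
\sum_j(\ell|u_j|\ell^{-1})+(\ell|h|\ell^{-1})=\sum_I(\ell_I|\mu_I|\ell_I^{-1}),
$$
which is the amount by which $\sum\omega_I$ increases. By (\ref{eq:cocycle}) again, $\cF(f;X)$ is a space of rank $n$.

Here is the geometric meaning. Write $M=\mu$, and let $V=\C^n$ be the vector space on which $M$ acts. Define $g_j:E\to V$ by $g_1=g$, $g_{j+1}=g_ju_j$ and $g_{j+p}=Mg_jh^{-1}$. Let $F_j$ be the image under $g_j$ of the filtration at $t_j$. Then $F_{j+p}=MF_j$, and $g_j$ is a common splitting of $F_{j-1}$ and $F_j$. The $\gamma_j$ account for the choice of these splittings. Thus a point of $\cF(f;X)$ is an $M$-periodic sequence of filtrations in which neighbours have a common splitting, together with a point of $X_I$ over the monodromy of the graded pieces along each cycle $I$.

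Suppose that $f$ is smooth with transverse crossings, and that a smooth front $f^I$ of rank $m_I$ is given for each cycle. If $I$ has length $r$ and $a\in I$, replace the sheets of $I$ by
$$
f_a(t-j)+\varepsilon f^I_b\bigl((t-j)/r\bigr),\qquad 0\le j<r,
$$
where $b$ runs over the sheets of $f^I$ and $\varepsilon>0$ is small. The result is the {\it satellite} of $f$ with {\it patterns} $f^I$.

\begin{lemma}\label{le:fronts}
\begin{itemize}
\item[(a)] The space $\cF(f;X)$ is unchanged when an order is inserted between two consecutive ones, provided that it agrees with them on every pair on which they agree. It is independent of the times $t_j$ and invariant under isotopy.
\item[(b)] The letter $\mu_I$ may be put at any place along the cycle $I$. Putting the moment maps of two spaces $X'$, $X''$ at two places of one cycle gives the same space as putting $X'\fus X''$ on it.
\item[(c)] If $X_I=\cF(f^I;X^I)$ for all $I$, then $\cF(f;X)$ is the space of the satellite.
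\end{itemize}
\end{lemma}

\begin{proof}
(a) The group $U'$ of the new order contains $U_j\cap U_{j+1}$, and each of its blocks lies in $U_j$ or in $U_{j+1}$. So $U'=(U_j\cap U')(U'\cap U_{j+1})$. The new letter can therefore be gauged to $1$, and the remaining gauge group is $U_j\cap U_{j+1}$. The initial time can be shifted by (\ref{eq:rot}). Any two choices of times have a common refinement. In an isotopy, a choice of times remains admissible for nearby fronts and gives the same orders.

(b) A block diagonal letter passes freely through the $u_j$, through $w_\pi$, and through letters supported on other sheets. By (\ref{eq:rot}) it also passes from one end of the word to the other. So it can be carried along its cycle in either direction. When $\mu'$ and $\mu''$ are adjacent, multiplying them produces the fusion term $(\mu'|\mu'')$.

(c) Reparametrising the patterns is an isotopy of the satellite for small $\varepsilon$. So we may assume that their crossings lie in short intervals free of crossings of $f$. A filtration for the satellite is a coarse filtration, belonging to $f$, together with filtrations of its graded pieces. Across a crossing of $f$, two of these have a common splitting exactly when the coarse filtrations have one and the filtrations of the graded pieces agree. Across a crossing of a pattern, the coarse filtrations must be equal and those of the graded pieces must have a common splitting. Hence the two spaces classify the same data.

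To compare the forms, use $H$ to make the letter $g$ of each $\cF(f^I;X^I)$ equal to $1$. Then $\mu_I$ is the product of the remaining letters, and $\omega_I$ is their bracket plus the forms of $X^I$. Substituting in (\ref{eq:word}) and using (\ref{eq:cocycle}) gives the form of the satellite.
\end{proof}

By (a), simultaneous crossings can be separated, and consecutive crossings of disjoint pairs can be interchanged.

The front $f_\Theta$ of an irregular class is given by the functions $\operatorname{Re}q_a$ on a small circle $|z|=\rho$, traversed in the direction in which the Stokes factors are written.

\begin{prop}\label{pr:compare}
For all $X$ we have $\cA(\Theta;X)\cong\cF(f_\Theta;X)$.
\end{prop}

\begin{proof}
Choose times $t_j$ which avoid and separate the oscillating directions, and which include a time close to each singular direction. For small $\rho$, the orders at these times are the dominance orders of the $e^{q_a}$. Each Stokes group lies in the corresponding $U_j$. Setting the other $u_j$ equal to $1$ defines a map $\cA\to\cF$ which preserves $\mu$ and $\omega$.

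To see that it is an isomorphism, first let the $\mu_I$ be free variables in $H$, and do not divide by $H$. The source then classifies framed Stokes graded local systems on a punctured disc. The target classifies framed Stokes filtered local systems, and the map takes a grading to its filtrations. By \cite[Theorem 1.1]{B2}, a Stokes filtered local system has a unique Stokes grading which splits its filtrations. So the map is a bijective morphism of smooth connected varieties, and hence an isomorphism. Now pull back along $\prod X_I\to H$ and divide by $H$.
\end{proof}

\subsection{Edges of the Newton polygon}
Let $\lambda=k/r\ge0$ be in lowest terms, and let $X$, $Y$ be spaces of ranks $m\geq1$ and $m_0\ge0$. We denote by $N_\lambda(X;Y)$ the space of the following front. It has a cycle of sheets $-\cos2\pi(\lambda t+i/r)$, $i\in\Z/r$, carrying $X$, and a {\it level sheet} of constant height $0$, carrying $Y$. The level sheet is absent if $m_0=0$. For $\lambda>0$ this is the front of an irregular class, so Proposition \ref{pr:compare} applies to it.

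Part (c) of the next lemma is a form of the decomposition by levels in \cite{B1,BY}.

\begin{lemma}\label{le:edges}
\begin{itemize}
\item[(a)] If the classes $C$, $C'$ have no common eigenvalue, then $N_0(C;C')$ is the conjugacy class $C\oplus C'$.
\item[(b)] For $\lambda=k/r>0$ we have $N_\lambda(X;N_\lambda(X';Y))\cong N_\lambda(N_k(X;X');Y)$.
\item[(c)] If $\kappa(\Theta)>0$, then $\cA(\Theta;C)$ is isomorphic to a space
\begin{equation}\label{eq:polygon}
N_{\lambda_1}\bigl(X_1;N_{\lambda_2}(X_2;\dots N_{\lambda_e}(X_e;C_0)\dots)\bigr),\qquad\lambda_1\ge\dots\ge\lambda_e>0 .
\end{equation}
Here $\lambda_j=k_j/r_j$, $\lambda_1=\kappa(\Theta)$, and $C_0$ is a class, possibly of rank $0$. Each $X_j$ is of the form $\cA(\Theta_j;C_j)$, where $\kappa(\Theta_j)<k_j$ and $\Theta_j$ has fewer monomials than $\Theta$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) The word has a single letter $u$. Since the spectra are disjoint, a unique $\gamma_1$ makes $u=1$. So the space is $G\times_H(C\times C')$. The map $\mu$ identifies it with $C\oplus C'$, the inverse being given by the spectral projectors. The forms agree by (\ref{eq:cocycle}).

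For (b) and (c), note that $\operatorname{Re}(ce^{2\pi i\lambda t})$ has only simple zeros when $c\neq0$ and $\lambda>0$. So any deformation of a front made of such functions, all with the same $\lambda$, is an isotopy as long as the sheets remain distinct.

(b) By Lemma \ref{le:fronts}(c), the left side has two cycles of amplitudes $1$ and $\varepsilon$, and a level sheet. Increase the second amplitude until it is close to $1$. The front is now a satellite with the pattern $(-\cos2\pi kt,\,0)$, and this gives the right side.

(c) Let $\lambda=k/r=\kappa(\Theta)$, and keep only the terms $cz^{-\lambda}$ of the $q_a$. The distinct nonzero terms form cycles of length $r$. Fix one term in the $j$-th cycle. The remainders of the $q_a$ with this leading term form an irregular class $\Theta_j$ in the variable $z^{1/r}$, with $\kappa(\Theta_j)<k$. The $q_a$ of order less than $\lambda$ form a class $\Theta_0$.

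As $\rho\to0$, the remainders become $C^1$-small compared with the leading terms. So $f_\Theta$ is isotopic to the satellite of the front of leading terms with patterns $f_{\Theta_j}$. Deform the leading coefficients, keeping their $r$-th powers distinct and nonzero, to $-1,-\varepsilon,-\varepsilon^2,\dots$. Lemma \ref{le:fronts}(c) then gives $N_\lambda(X_1;N_\lambda(X_2;\dots;Y))$, where $Y$ is the space of $\Theta_0$. Repeat the argument with $\Theta_0$.
\end{proof}

\section{The chewing-gum moves in arbitrary rank}\label{se:moves}

Each move is an embedding whose image is the locus on which a linear map $\psi$ between two fibres of the same dimension is invertible.

\subsection{Hole-hooking}
\begin{prop}\label{pr:hook}
Let $k\ge1$ be an integer, let $X,C$ have rank $m$, and let $Y,C'$ have rank $m_0$. There is an embedding
$$
N_k(X\fus C;\,Y\fus C')\hookrightarrow N_{k-1}(X;Y)\fus N_0(C';C).
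$$
Its image is the locus where a natural map $\psi$ from the fibre of $X$ to the fibre of $C$ is invertible.
\end{prop}

\begin{proof}
Let $P_+$ and $P_-$ be the stabilisers of $\C^m$ and $\C^{m_0}$ in $\C^m\oplus\C^{m_0}$, with unipotent radicals $U_\pm$. Present $N_{k-1}(X;Y)$ by $2k-1$ letters in $U_+,U_-,\dots,U_+$, so that its gauge group is $P_+$. Present $N_0(C';C)$ by one letter $u\in U_-$, with gauge group $P_-$. The right side then has the word
\begin{equation}\label{eq:hookword}
(g|u_1|\dots|u_{2k-1}|h|g^{-1}|g'|u|h'|g'^{-1}).
\end{equation}
Put $F=g\C^m$ and $F'=g'\C^{m_0}$, and let $\psi$ be the map $F\to V/F'$. It is invertible exactly when $g^{-1}g'\in P_+P_-$. On this locus we can gauge $g'=g$, and the remaining gauge group is $P_+\cap P_-=H$. Cancel $g^{-1}g$, move $h$ through $u$, and multiply $h$ by $h'$. The last step produces the fusion terms of $X\fus C$ and $Y\fus C'$. What remains is a word with $2k$ letters in $U_+,U_-,\dots,U_-$, which is the presentation of the left side.
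\end{proof}

\subsection{Cusp removal}\label{ss:removal}
A fraction $\lambda=k/r>0$ with $r\ge2$ has {\it Farey parents} $\lambda'=k'/r'>\lambda''=k''/r''\ge0$, determined by
$$
k=k'+k'',\qquad r=r'+r'',\qquad k'r''-k''r'=1,\qquad r',r''\geq1 .
$$

\begin{prop}\label{pr:remove}
For spaces $X'$, $X''$ of the same rank and any $Y$, there is an embedding
$$
N_\lambda\bigl(X'\fus(-X'');Y\bigr)\hookrightarrow N_{\lambda'}\bigl(X';N_{\lambda''}(X'';Y)\bigr).
$$
Its image is the locus where a natural map $\psi$ from the fibre of $X''$ to the fibre of $X'$ is invertible.
\end{prop}

\begin{proof}
{\it Step 1: a front for the right side.} For small $\beta>0$ consider the phases
$$
\theta'_i=\lambda't+i/r'-\beta,\qquad\theta''_i=\lambda''t+i/r''-\beta,\qquad i\in\Z .
$$
By Lemma \ref{le:fronts}, the right side is the space of the front with {\it fast} sheets $-\cos2\pi\theta'_i$, {\it slow} sheets $-\varepsilon\cos2\pi\theta''_i$, and a level sheet. Since $k'r''-k''r'=1$, a fast and a slow phase agree modulo $1$ only at integer times. At each such time this happens for exactly one pair of sheets, and the common phase is $-\beta$.

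Increase $\varepsilon$ to $1$. The quantity $f^2+(\dot f/2\pi\lambda')^2$ equals $1$ on a fast sheet. On a slow sheet it is less than $1$, unless $\varepsilon=1$ and the phase lies in $\frac12\Z$. As $-\beta\notin\frac12\Z$, no tangency occurs, so this is an isotopy. Raising the level sheet to any height below $1$ is also an isotopy. We raise it so that it is the top sheet at some fixed non-integer time $t_*$, for all small $\beta$.

Let $a$ be the slow sheet and $b$ the fast sheet with index $0$. Near $t=0$ they are the two lowest sheets. They cross at $t=0$ and again at $t=2\beta/(\lambda'+\lambda'')$, and $b$ is below $a$ between these times. We call this interval, and each of its integer translates, the {\it bump}. By Lemma \ref{le:fronts}(a), we can move the crossings of other sheets out of it. We may then choose $t_1,t_2,t_3$ just before, inside and just after the bump, with no other crossings between them.

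{\it Step 2: erasing the crossing at $t=0$.} List all the phases in increasing order, as continuous nondecreasing functions $\vartheta_i(t)$, $i\in\Z$. Then $\vartheta_{i+r}=\vartheta_i+1$. The set of phases is $1$-periodic in $t$, and $\vartheta_1+\dots+\vartheta_r$ has derivative $k$, so $\vartheta_i(t+1)=\vartheta_{i+k}(t)$. For $0<s\le1$, the functions
$$
\vartheta_i^s=(1-s)\vartheta_i+s\,(kt+i)/r
$$
have the same periodicities, and they increase strictly in $t$ and in $i$. Two of the sheets $-\cos2\pi\vartheta^s_i$ therefore cross exactly when the strictly increasing function $\vartheta_i^s+\vartheta_j^s$ is an integer. They cross the level sheet when $\vartheta^s_i$ takes one of two fixed values modulo $1$. So these fronts are all isotopic.

For $s=1$ we get the front of $N_\lambda$, with its level sheet raised. For small $s$ we get the front of Step 1 with the first crossing of each bump erased and the two sheets reconnected there.

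{\it Step 3: the word.} In the front of Step 1 we have $U_1=U_3$. The group $U_2$ is the semidirect product of $U_1\cap U_2$ and the block $\operatorname{Hom}(E_a,E_b)$. Let $\psi$ be the component of $u_2$ in this block. We can gauge $u_2$ to $1+\psi$. The sheets $a$ and $b$ lie on different cycles, so where $\psi$ is invertible we can use $H$ to make $\psi=1$. This reduces $GL_m\times GL_m$ to its diagonal. On $E_a\oplus E_b$ we then have
$$
u_2=\begin{pmatrix}1&0\\1&1\end{pmatrix}=v\,w\,v,\qquad
v=\begin{pmatrix}1&1\\0&1\end{pmatrix}\in U_1,\qquad
w=\begin{pmatrix}0&-1\\1&0\end{pmatrix}.
$$
These matrices are constant. So the word $u_1u_2\cdots u_ph$ can be rewritten freely as
$$
(u_1v)\,(wvu_3w^{-1})\,(wu_4w^{-1})\cdots(wu_pw^{-1})\,(wh).
$$
The new unipotent letters range over the groups of the reconnected front. The remaining gauge freedom at $u_2$ is one copy of $U_1\cap U_2$, which becomes the gauge group of the surviving crossing. The other unipotent gauge groups correspond under conjugation by $w$.

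Finally, the letter $wh$ joins the fast and slow cycles into a single cycle. This cycle carries $\mu'$, $\mu''$ and the sign $-1$ of $w$. Lemma \ref{le:fronts}(b) and Step 2 complete the proof.
\end{proof}

\section{Wild character varieties as open subsets of tame ones}\label{se:algorithm}

\subsection{The algorithm}
Let $\Lambda\subset\C^*$ be generated by $-1$ and the eigenvalues of the formal monodromies at all marked points. Parameters $\tau_1,\tau_2,\dots$ are {\it generic} if no nontrivial Laurent monomial in them lies in $\Lambda$. Such parameters exist because $\Lambda$ is countable. Each step below uses a new parameter $\tau$.

A {\it product} means a fusion product of conjugacy classes. It can always be lengthened by appending identity classes. If $X$ is a product, we regard $\tau X$ as the product in which the first class is multiplied by $\tau$. Note that $X\fus X'=(\tau X)\fus(\tau^{-1}X')$.

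\smallskip\noindent{\bf Step H.} Let $X$, $Y$ be products of $k\ge1$ classes, and let $C$, $C'$ be classes. Proposition \ref{pr:hook} and Lemma \ref{le:edges}(a) give
$$
N_k(X\fus C;Y\fus C')\hookrightarrow N_{k-1}(\tau X;Y)\fus(C'\oplus\tau^{-1}C).
$$
If $k=1$, the first factor on the right is the class $\tau X\oplus Y$. So $k$ such steps embed the left side in a product of $k+1$ classes.

\smallskip\noindent{\bf Step R.} Let $\lambda=k/r$ with $r\ge2$, and let $X$ be a product of $k+1$ classes. Append an identity class. Write the result as $X'\fus X''$, with $k'+1$ and $k''+1$ classes respectively. Proposition \ref{pr:remove} gives
$$
N_\lambda(X;Y)\hookrightarrow N_{\lambda'}\bigl(\tau X';N_{\lambda''}(-\tau^{-1}X'';Y)\bigr).
$$
We use this with $\lambda''=0$ only when $Y$ is a class. The inner space is then the class $(-\tau^{-1}X'')\oplus Y$.

\begin{proof}[Proof of Theorem \ref{th:local}]
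We use induction on the number of monomials in $\Theta$. If there are none, $\cA(\Theta;C)$ is a class. Otherwise write it in the form (\ref{eq:polygon}). An embedding of an argument of $N_\lambda$ induces an embedding of $N_\lambda$. So, by induction, we may replace each $X_j$ by a product of $k_j+1$ classes. The next two operations preserve this shape.

If two slopes are equal, merge them by Lemma \ref{le:edges}(b). Then embed the resulting space $N_{k_j}(X_j;X_{j+1})$ in a product of $k_j+1$ classes by Step H.

If the slopes are distinct and not all integers, choose one, $\lambda$, with the largest denominator. Every fraction strictly between $\lambda''$ and $\lambda'$, other than $\lambda$, has a larger denominator. So this interval contains no other slope and no integer. In particular, if $\lambda''=0$, then $\lambda$ is the last slope and its second argument is a class. Step R therefore applies. It keeps the slopes in weakly decreasing order and at most $\lceil\kappa\rceil$.

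Each Step R replaces a denominator by two smaller ones, so we arrive at distinct integer slopes. Now work from the innermost edge outwards. At an edge of slope $k$, lengthen the second argument to $k+1$ classes and apply Step H $k$ times. The result is a product of $\lceil\kappa\rceil+1$ classes.
\end{proof}

\begin{example}
Let $\Theta$ consist of the seven branches of $z^{-2/7}$. Table \ref{tab:ex} shows the result of the successive Steps R, after merging. A final Step H gives two semisimple classes, with eigenvalue multiplicities $(2,2,1,1,1)$ and $(5,1,1)$. Their dimensions $38$ and $22$ add up to $\dim\cA(\Theta;C)=60$.
\end{example}

\begin{table}[h]
\begin{center}
\begin{tabular}{|c|c|c|}\hline
slopes&ranks of the $X_j$&multiplicities of $C_0$\\ \hline
$2/7$&$1$&--\\
$1/3,\ 1/4$&$1,\ 1$&--\\
$1/3$&$2$&$(1)$\\
$1/2$&$2$&$(2,1)$\\
$1$&$2$&$(2,2,1)$\\ \hline
\end{tabular}
\end{center}
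\caption{The algorithm for $z^{-2/7}$.}\label{tab:ex}
\end{table}

\subsection{Passing to the quotient}
Applying the algorithm to every factor of (\ref{eq:Z}) gives a chain of embeddings
$$
Z=Z_0\subset Z_1\subset\dots\subset Z_L=T,
$$
where $T$ is the tame space. Each $Z_i$ is built from doubles and classes by fusion and the operations $N_\lambda$. The inclusion $Z_{i-1}\subset Z_i$ is one Step H or R, with parameter $\tau_i$, applied to one constituent. The fibres of all the cycles form $G$-equivariant vector bundles on $\overline Z_i$. The subset $\overline Z_{i-1}$ is the locus where the map $\psi$ between two of them is invertible.

\begin{lemma}\label{le:sat}
Let $z\in\overline Z$ satisfy $\mu(z)=1$, and let $\chi$ be a one-parameter subgroup of $G$. If $z_0=\lim_{s\to0}\chi(s)z$ exists in $\overline T$, then $z_0\in\overline Z$.
\end{lemma}

\begin{proof}
We assume that $z_0\in\overline Z_i$ and show that $z_0\in\overline Z_{i-1}$. Since $\chi$ fixes $z_0$, it acts on all the fibres at $z_0$. It preserves the filtrations and commutes with all moment maps.

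Fix a weight $\nu$ of $\chi$. On the corresponding weight space, the determinant of the moment map (\ref{eq:word}) is, up to sign, the product of those of the $\mu_I$. The commutators have determinant $1$. So $\mu(z_0)=1$ implies that the eigenvalues of weight $\nu$ of all the classes occurring in $Z_i$ have product $\pm1$.

Here we count the classes as they occur in Propositions \ref{pr:hook} and \ref{pr:remove}, before direct sums are formed. The parameter $\tau_i$ then occurs in exactly two of them, with opposite exponents. One acts on the source of $\psi$ and the other on its target. By genericity, the source and target have weight spaces of equal dimension, for every $\nu$.

Hence $\chi$ acts trivially on the fibre at $z_0$ of the line bundle of which $\det\psi$ is a section. The pull-back of this bundle under $\C\ni s\mapsto\chi(s)z$ is therefore equivariantly trivial, and the invariant section $\det\psi$ is constant. It is nonzero at $z$, and so also at $z_0$.
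\end{proof}

\begin{proof}[Proof of Theorem \ref{th:global}(a) and (b)]
The set $\mu^{-1}(1)\setminus\overline Z$ is closed and invariant in $\overline T$. By Lemma \ref{le:sat} and the Hilbert--Mumford criterion, it meets the orbit closure of no point of $\mu^{-1}(1)\cap\overline Z$. So $\mu^{-1}(1)\cap\overline Z$ is the full preimage of an open subset of $\cM(\overline\fc)$, and this subset is its quotient $\cM(\Theta,\overline C)$.

The quasi-Poisson bracket is determined by $\mu$, $\omega$ and the action \cite{AKSM}. The embedding preserves it on the dense subset $Z\subset\overline Z$, hence everywhere. So the map of quotients is Poisson, which proves (a).

By Lemma \ref{le:sat}, a point of $\mu^{-1}(1)\cap Z$ is irreducible in $Z$ if and only if it is irreducible in $T$. Since $\omega$ is preserved, (b) follows.
\end{proof}

\section{Density of the image}\label{se:density}

We now prove Theorem \ref{th:global}(c). We need the following classical fact, which underlies Laffey's theorem on commutators of rank one \cite{La}.

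\begin{lemma}\label{le:rankone}
If $[\eta,A]$ has rank one, then $A$ preserves $\ker\eta$ or $\operatorname{im}\eta$.
\end{lemma}

\begin{proof}
If $[\eta,A]$ vanishes on $\ker\eta$, then $A$ preserves $\ker\eta$. Otherwise the image of $[\eta,A]$ is spanned by $\eta Ax$ for some $x\in\ker\eta$. Then $A\eta y=\eta Ay-[\eta,A]y$ lies in $\operatorname{im}\eta$ for all $y$.
\end{proof}

Let $R$ be the irreducible part of $\mu^{-1}(1)\subset T$. It suffices to show that $R\cap Z_{i-1}$ is dense in $R\cap Z_i$ for each $i$. Suppose that it is not. Then there is a nonempty open set $O\subset R\cap Z_i$ on which $\psi$ is singular and of constant rank. We shall show that a point $z\in O$ is reducible, which is a contradiction.

Let $B$ be the constituent of $Z_i$ produced by the $i$-th step, that is, the right side of Step H or R. Let $V$ be the vector space on which its moment map $M$ acts.

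\subsection{A null vector of rank one}
Shrink $O$ to an analytic neighbourhood of $z$. We claim that, in a suitable gauge over $O$, the word of $B$ contains consecutive letters $u,y,u'$ as follows. The letters $u\in U$ and $u'\in U'$ are unipotent, $y$ is constant, and there is a constant matrix $\delta$ of rank one such that
$$
e=1+s\delta\in U,\qquad y^{-1}ey\in U'\qquad\text{for all }s\in\C .
$$

In Step H, the dimension of $F\cap F'=\ker\psi$ is constant. So $y=g^{-1}g'$ stays in one double coset $P_+yP_-$ and can be gauged to a constant. Move $h$ to the left of $u_{2k-1}$ in (\ref{eq:hookword}). Choose $\delta$ so that $g\delta g^{-1}$ has image in $F\cap F'$ and vanishes on $F+F'$.

In Step R, gauge $\psi$ to a constant and take the letters $u_1$, $y=1+\psi$, $u_3$. Choose $\delta:E_b\to E_a$ with $\psi\delta=0$ and $\delta\psi=0$. This proves the claim.

Replace $u$ by $ue$ and $u'$ by $y^{-1}e^{-1}yu'$, keeping all other data. The product $uyu'$ does not change, so this defines a map $\C\times O\to\mu^{-1}(1)\subset Z_i$. By (\ref{eq:cocycle}), the pull-back of $\omega$ under this map differs from its pull-back under the projection to $O$ by
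$$
(e|y|y^{-1}e^{-1}y)=(e|e^{-1})=0 .
$$
So the vector $v=\partial/\partial s$ at $(0,z)$ lies in the kernel of $\omega|_R$. It is therefore tangent to the $G$-orbit of $z$.

\subsection{An invariant collection of subspaces}
Outside $B$, and inside its arguments, describe every $N_\lambda$ by Stokes matrices, as in Proposition \ref{pr:compare}. These parts of $z$ are then collections of linear maps between $\C^n$ and the fibres of the cycles. The maps are the elements of the classes and doubles, and the blocks of the Stokes matrices and of the matrices $g^{\pm1}$. The only gauge freedom in them is a change of basis in the fibres.

Let $\bV$ be the direct sum of $\C^n$ and all the fibres, omitting the fibres of the two arguments of any $N_0$ in $B$. Recall that these arguments are single classes. Note that $V$ is a summand of $\bV$.

Since $v$ is tangent to the orbit, there is $\xi\in\operatorname{End}\bV$, preserving each summand, with the following property. If a linear map $A$ between summands is determined by the point and the bases of the fibres, then its derivative along $v$ is $[\xi,A]$. Call $A$ {\it fixed} if it does not depend on $s$. Fixed maps commute with $\xi$. They include $M$ and all the maps listed above.

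One map has a derivative of rank one. In Step H it is the moment map $M_1$ of the second factor of $B$. In Step R it is the inclusion $\iota=g_2|_{E_b}:E_b\to V$ of the lowest subspace of $F_2$. In particular $\xi$ is not a scalar. Subtract an eigenvalue from $\xi$, and call the result $\eta$. By Lemma \ref{le:rankone}, either $\ker\eta$ or $\operatorname{im}\eta$ is a subspace
$$
0\ne\bV'\ne\bV
$$
which is preserved by all fixed maps, and by $M_1$ or $\iota$ respectively. It is the sum of its components in the summands of $\bV$, which we denote by $V'$, $E'_c$, and so on.

We now show that $B$ can be presented by matrices which preserve these subspaces.

\subsection{The case of Step H}
The subspace $V'$ is preserved by $M_1$ and by the moment map $MM_1^{-1}$ of the first factor. If $k=1$, both factors are classes and there is nothing more to prove.

If $k\ge2$, the splittings $g_2,\dots,g_{2k-1}$ of the first factor are uniquely determined by its filtrations. They and their inverses are fixed, so they identify $E'=\bigoplus E'_c$ with $V'$. Choose the gauge $g_1=g_2$. Then $g_1$ and $g_{2k}=MM_1^{-1}g_1h^{-1}$ have the same property. Hence all the letters $u_j=g_j^{-1}g_{j+1}$ preserve $E'$.

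\subsection{The case of Step R}
We use the front of Section \ref{ss:removal}, with one crossing between consecutive times. For each time $t_j$, let $\gr_cV'\subset E_c$ be the image of $V'\cap F_{j,\le c}$ in the graded piece of the sheet $c$.

When $c$ moves up through a crossing, the subspaces $F_{<c}$ and $F_{\le c}$ grow, and the identification of graded pieces is induced by the inclusion. So $\gr_cV'$ can only grow when $c$ moves up, and only shrink when $c$ moves down. The sum of the dimensions of the $\gr_cV'$ is always $\dim V'$. So if the subspace of one sheet is unchanged at a crossing, the subspace of the other is unchanged too.

When $c$ is the bottom sheet there is an inclusion $E_c\to V$. When it is the top sheet there is a projection $V\to E_c$. The deformation changes only $g_2$, $g_3$ and their translates, multiplying $g_2$ and $g_3$ on the right by $e$. Hence each inclusion is fixed or is a translate $M^j\iota h^{-j}$. Each projection is fixed, except possibly that of the slow sheet inside its own bump.

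A fast sheet $c$ moves monotonically from the bottom to the top and back. At the bottom, the inclusion gives $\gr_cV'\supset E'_c$. At the top, the projection gives $\gr_cV'\subset E'_c$. Therefore
\begin{equation}\label{eq:gr}
\gr_cV'=E'_c\quad\text{at all times.}
\end{equation}
If $\lambda''>0$, a slow sheet moves in the same way apart from its bumps. Both crossings of a bump are with a fast sheet, so they do not change its subspace. Hence (\ref{eq:gr}) also holds for the slow sheets in this case.

The remaining sheets have constant height and never cross each other. So their subspaces $\gr_cV'$ do not depend on the time. As $MV'=V'$, these subspaces are preserved by $h$. If $\lambda''=0$, these sheets carry the classes whose fibres were omitted from $\bV$, and we take (\ref{eq:gr}) as the definition of $E'_c$.

If $\lambda''>0$, it remains to prove (\ref{eq:gr}) for the level sheet, if there is one. It is on top at the time $t_*$, which lies outside the bumps. Every sheet $c$ moves monotonically between $t_*$ and some time at which it is on top. Let $\phi_c:V\to E_c$ be its projection at that time. At $t_*$, this map vanishes on $F_{<c}$ and induces the identity on the graded piece of $c$. So $(\phi_c):V\to\bigoplus_cE_c$ is a fixed isomorphism, and it takes $V'$ onto $\bigoplus_cE'_c$. In particular (\ref{eq:gr}) holds for the level sheet at $t_*$, and hence always.

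Now consider a crossing of two sheets $c$, $d$. The two filtrations decompose the corresponding subquotient of $V$ as $E_c\oplus E_d$. By (\ref{eq:gr}), the subspace which $V'$ induces there contains $E'_c$ and $E'_d$, and has the dimension of their sum. So it equals $E'_c\oplus E'_d$. We can therefore choose the common splittings $g_1,\dots,g_p$ so that $g_j(E')=V'$. The same then holds for $g_{p+1}=Mg_1h^{-1}$, and all the letters $u_j$ preserve $E'$.

\subsection{Conclusion}
In both cases $z$ is represented by matrices which all preserve the chosen subspaces. Each matrix $g$ identifies the subspace in its target with the sum of the subspaces in the fibres of its sheets. So if the component of $\bV'$ in $\C^n$ were $0$ or $\C^n$, then $\bV'$ would be $0$ or $\bV$.

Choose complements, and let $\chi$ act with weight $1$ on the subspaces and weight $0$ on the complements. Then $\chi$ is non-central on $\C^n$, and $\lim_{s\to0}\chi(s)z$ exists in $\overline Z_i\subset\overline T$. This contradicts the irreducibility of $z$ and proves Theorem \ref{th:global}(c). \qed

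\section{Painlev\'e monodromy manifolds and the Deligne--Simpson problem}\label{se:appl}

\subsection{Rank two}
For a trace-free irregular class of rank two, the front has two sheets with $2\kappa$ crossings in each period, one for each bordered cusp of \cite{CMR}. Step H embeds a hole with $2k$ cusps in a hole with $2k-2$ cusps and a puncture. Step R embeds a hole with $2k-1$ cusps in a hole with $2k$ cusps. For the Painlev\'e equations, with parameters related as in Section \ref{se:algorithm}, we obtain the open inclusions
\begin{gather*}
\cM_{PI}\subset\cM_{PII^{JM}}\subset\cM_{PIV}\subset\cM_{PV}\subset\cM_{PVI},\qquad\cM_{PII^{FN}}\subset\cM_{PIV},\\
\cM_{PIII^{D_8}}\subset\cM_{PIII^{D_7}}\subset\cM_{PIII^{D_6}}\subset\cM_{PV},\qquad\cM_{PV_{deg}}\subset\cM_{PV}.
\end{gather*}
Thus each of these wild character varieties is an open subset of a $PVI$ cubic. These surfaces can also be studied directly; see \cite{Kl,PR} for $PV$, and \cite{BHOS} for their toric models.

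\subsection{The irregular Deligne--Simpson problem}
Let $\fc_1,\dots,\fc_N$ be classes in $GL_n(\C)$. Let $\zeta_{i1},\dots,\zeta_{iw_i}$ be the roots of the minimal polynomial of $M_i\in\fc_i$. Consider the star-shaped graph with legs of lengths $w_i-1$. Define a vector $\alpha$ on it, with $n$ at the centre and
$$
\alpha_{ij}=\operatorname{rank}(M_i-\zeta_{i1})\cdots(M_i-\zeta_{ij})
$$
at the $j$-th vertex of the $i$-th leg. For any vector $\gamma$, let $\gamma_{i0}$ be its central entry, put $\gamma_{iw_i}=0$, and set
$$
\zeta^{[\gamma]}=\prod_{i,j}\zeta_{ij}^{\gamma_{i,j-1}-\gamma_{ij}},\qquad p(\gamma)=1-\tfrac12(\gamma,\gamma),
$$
where $(\ ,\ )$ is the Cartan form of the graph.

\begin{cor}\label{co:DS}
Prescribe arbitrary formal types of rank $n$ at finitely many points of $\mathbb P^1$. Let $\fc_1,\dots,\fc_N$ be the classes given by the algorithm of Section \ref{se:algorithm}. An irreducible algebraic connection on the complement of these points, with these formal types, exists if and only if the following conditions hold:
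\begin{itemize}
\item[(a)] $\alpha$ is a positive root and $\zeta^{[\alpha]}=1$;
\item[(b)] $p(\alpha)>\sum_lp(\gamma^l)$ whenever $\alpha=\sum_l\gamma^l$ is a sum of two or more positive roots with $\zeta^{[\gamma^l]}=1$.
\end{itemize}
\end{cor}

\begin{proof}
By the irregular Riemann--Hilbert correspondence \cite{B2}, such a connection exists exactly when $\cM^\irr(\Theta,C)\ne\emptyset$. By \cite[Theorem 1.1]{CBH}, conditions (a) and (b) hold exactly when $M_1\cdots M_N=1$ has an irreducible solution with $M_i\in\fc_i$. Now apply Theorem \ref{th:global}(c).
\end{proof}

This is a finite test, in which the parameters $\tau_i$ are treated as independent variables.

\subsection{Irreducibility}
\begin{cor}\label{co:irred}
Every nonempty wild character variety $\cM(\Theta,\overline C)$ for $GL_n(\C)$ is irreducible and normal, and it is Poisson birational to $\cM(\overline\fc)$.
\end{cor}

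\begin{proof}
By \cite[Theorem A]{Sh2}, a nonempty tame character variety with local monodromies in the closures of arbitrary conjugacy classes is irreducible and normal, in every genus. Now apply Theorem \ref{th:global}(a).
\end{proof}

\appendix
\section{A counterexample for $PGL_7$}

The spaces of \cite{BY} are defined for every connected reductive group, and the unramified unfolding of \cite{HY} works in that generality. In the ramified case the group matters.

\begin{prop}
Let $W$ be the reduced space of Stokes data for $PGL_7(\C)$ and the irregular class of $z^{-2/7}$. There is no birational map, compatible with the moment maps, from $W$ to a fusion product of conjugacy classes of $PGL_7(\C)$.
\end{prop}

\begin{proof}
The formal monodromy lies in the coset of the diagonal torus determined by a $7$-cycle $w\in SL_7$. This coset is a single orbit under conjugation by the torus. The stabiliser of $w$ has order $7$. For a suitable numbering of the sheets it is generated by $\sigma=\operatorname{diag}(1,\zeta,\dots,\zeta^6)$, where $\zeta=e^{2\pi i/7}$. The product $\mathrm{Sto}$ of the Stokes groups has dimension $42\cdot\frac27=12$. So
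$$
W=(PGL_7\times\mathrm{Sto})/\langle\sigma\rangle,\qquad\dim W=60 .
$$

On $PGL_7\times\mathrm{Sto}$ the moment map lifts to $gS_1\cdots S_dwg^{-1}\in SL_7$, and $\sigma$ multiplies this lift by $\zeta^{\pm1}$. Hence the pull-back to $W$ of the covering $SL_7\to PGL_7$ is irreducible. So the moment map does not lift to $SL_7$ on any nonempty Zariski open subset of $W$.

Suppose that a birational map to a product of classes exists. Then one of the classes does not lift isomorphically to $SL_7$. Since $7$ is prime, its preimage is a single class, stable under multiplication by $\zeta$. This class has seven distinct eigenvalues, and so has dimension $42$. The dimensions of the other classes must add up to $18$. But the dimension of a class is $49-\sum n_i^2$ for a partition $(n_i)$ of $7$, so it is $0$, $12$, or at least $20$. No sum of such numbers equals $18$.
\end{proof}

This argument uses the fundamental group of $PGL_7$. We do not know whether Theorem \ref{th:local} holds for all simply connected groups.

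\end{document}
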